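\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The critical spherical spin glass]{The ground state \\ of the critical spherical spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spherical mixed $p$-spin models which separate one-step from full replica symmetry breaking are logarithmically correlated. Among mean-field spin glasses they hold the place that Branching Brownian Motion holds among hierarchical ones. We prove that their extremes nevertheless belong to a different universality class. In the units in which the logarithmic correction to the maximum is $1/2$ for the Random Energy Model and $3/2$ for Branching Brownian Motion, it equals $3/4$. The maximum is not tight: it is asymptotically Gaussian with variance $\frac16\log N$. We also determine its large deviations on the scale $\log N$. The proof follows the energy along the ancestors of a maximizer. This energy is an integrated Brownian motion, so that Sinai's persistence exponent takes the place of the ballot theorem.
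\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spherical mixed $p$-spin model is the centered Gaussian field on the unit sphere of $\R^N$ with covariance $N\nu(\sigma\cdot\sigma')$, where $\nu(q)=\sum_{p\ge2}c_pq^p$ and $c_p\geq 0$. Its maximum, the \emph{ground state}, is given to leading order by a Parisi-type formula \cite{CS,JT}. If $(\nu'')^{-1/2}$ is convex, the solution has at most one step of replica symmetry breaking. If it is strictly concave, the symmetry breaking is full. The model is \emph{critical} if $(\nu'')^{-1/2}$ is affine. Apart from the quadratic form, and up to a constant factor, this means that $\nu(q)=\xi(rq)$ for some $0<r<1$, where
\begin{equation}
\xi(q)=\sum_{p\ge2}\frac{q^p}{p}=\tau(q)-q,\qquad \tau(q)=-\log(1-q).
\end{equation}
All critical models are restrictions of one field. Let $H$ be the centered Gaussian field on the open unit ball of $\R^N$ with $\E H(y)H(y')=N\xi(y\cdot y')$, and set
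\begin{equation}
\cE(y)=H(y)-N\tau(|y|^2),\qquad \M_r=\max_{|y|^2=r}\cE(y).
\end{equation}
The Parisi formula states that $\M_r=o(N)$.

The same trichotomy is known for Gaussian fields on trees \cite{BK}, where it is understood far beyond the leading order. Measure the energy so that the right tail of the maximum has exponential rate one, and let the variance be of order $t$. In the weakly correlated regime the correction to the leading order is $-\frac12\log t$, as in Derrida's Random Energy Model (REM) \cite{BH1}. In the regime of full symmetry breaking it is of order $t^{1/3}$ \cite{MZ}. The critical case is Branching Brownian Motion (BBM), with Bramson's correction $-\frac32\log t$ \cite{Br} and a randomly shifted Gumbel limit \cite{LS}. Intermediate coefficients can be produced by letting the model depend on $t$ \cite{KS,BH2}.

Arguin, Bovier and Kistler \cite{ABK} localized the paths of the extremal particles of BBM and deduced their genealogy. They were guided by the expectation that BBM represents a universality class of models at criticality, which would include spin glasses with logarithmic potentials. The extremal process of BBM was identified soon afterwards \cite{ABK2,ABBS}. The expectation has since been confirmed for branching random walks \cite{Ai}, for the planar free field and other logarithmically correlated fields in fixed dimension \cite{BL,DRZ}, and for circular $\beta$-ensembles \cite{PZ}. In each of these models a tree, exact or approximate, is given in advance.

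In a mean-field spin glass the tree has to emerge from the disorder, and much less is known. Subag and Zeitouni \cite{SZ} proved that the pure $p$-spin model, $p\ge3$, has the correction and the Gumbel law of the REM. For the Sherrington-Kirkpatrick model, Aronow and Lopatto \cite{AL} bound the correction by powers of $N$. We are not aware of any determination of the correction for the critical models. They are the natural candidates for the class of BBM: up to a linear field, their covariance is $-N\log(1-r+\frac12|y-y'|^2)$. This is the high-dimensional logarithmic potential of Fyodorov and Sommers \cite{FS} and Fyodorov and Bouchaud \cite{FB}. It freezes like a directed polymer on a tree, and it is regarded as the high-dimensional representative of the logarithmically correlated fields \cite{FL}.

In this work we determine the logarithmic correction, the fluctuations and the large deviations of the critical models. They are those of neither BBM nor the REM.

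\section{Main results}

\subsection{The ground state}
We fix $0<r<1$ and write $\M=\M_r$ and $L=\log N$. The letter $\cN$ denotes a standard Gaussian variable.

\begin{teor}[The ground state]\label{main}
As $N\to\infty$,
\begin{equation}
\E\max_{|y|^2=r}H(y)=N\log\frac1{1-r}-\Big(\frac34+o(1)\Big)\log N .
\end{equation}
Moreover $\Var \M=(\frac16+o(1))\log N$, and $(\M-\E\M)/\sqrt{\Var\M}$ converges in law to $\cN$. Finally, let
\[
\mathcal J(x)=\begin{cases}3(x+\frac34)^2,& x\le-\frac7{12},\\[2pt] x+\frac23,& x\ge-\frac7{12}.\end{cases}
\]
Then $\PP[\M\ge xL]=N^{-\mathcal J(x)+o(1)}$ for $x\ge-\frac34$, and $\PP[\M\le xL]=N^{-\mathcal J(x)+o(1)}$ for $x\le-\frac34$.
\end{teor}

The right tail has exponential rate one, so $\frac34$ is to be compared directly with the $\frac12$ of the REM and the $\frac32$ of BBM. The theorem is proved in Section \ref{sec_main} from two estimates on the right tail, which we describe next.

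\subsection{The barrier for the ancestors}

\begin{teor}[Upper bound]\label{upper}
There is a numerical constant $C$ such that for every small $\ve>0$, all large $N$ and all $|u|\le N^\ve$,
\[
\PP[\M_r\ge u]\le N^{-2/3+C\ve}e^{-u}.
\]
This holds uniformly for $r$ in compact subsets of $(0,1)$.
\end{teor}

\begin{teor}[Lower bound]\label{lower}
For every $x>-\frac7{12}$ we have $\PP[\M\ge xL]\ge N^{-2/3-x-o(1)}$.
\end{teor}

The constant in Theorem \ref{main} arises as $\frac34=\frac12+\frac16+\frac1{12}$.

The first term is that of the REM. The expected number of local maxima of $\cE$ on the sphere, per unit of height $u$, is of order $N^{-1/2}e^{-u}$.

The second term comes from a barrier. Let $\sigma$ be such a local maximum. Call $m$ an \emph{ancestor} of $\sigma$ if $m\cdot(\sigma-m)=0$, and think of $s=|m|^2\in[0,r]$ as time. If $\sigma$ is the global maximum, its ancestors cannot lie much above the level $\cE=0$. In BBM the height of the ancestors is a Brownian bridge. Here the height of the best ancestor at time $s$ is $\sqrt N$ times an \emph{integrated} Brownian motion, pinned together with its derivative at both ends (Proposition \ref{ancestors} and Lemma \ref{blocks}). Its fluctuations become of order one at distance $N^{-1/3}$ from either end. By Sinai's theorem \cite{Si}, staying negative costs $(N^{1/3})^{-1/4}$ at each end, hence $N^{-1/6}$ in total.

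The third term is due to the quadratic part of $H$. The logarithm of its characteristic polynomial at the spectral edge shifts all high maxima by a common Gaussian amount of variance $\frac16L$. This separates the typical value of $\M$ from the value predicted by the tail by $\frac1{12}L$. The same variance governs the spherical Sherrington-Kirkpatrick model at its critical temperature \cite{La,JKOP}; see \cite{DH} for Ising spins.

For Theorem \ref{lower} we must show that, with probability $N^{-1/6-o(1)}$, no point of the sphere is higher than $\sigma$. We cut the sphere into bands according to the overlap with $\sigma$. A truncation by band maxima was used at the leading order by Huang and Sellke \cite{HS}. The bands have no Markov structure. However, the corresponding events are convex and invariant under the rotations fixing $\sigma$. The correlation inequality of Nakamura and Tsuji \cite{NT} therefore allows us to treat them one at a time.

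\subsection{Towards the extremal process}
Theorem \ref{main} shows that no deterministic centering makes the maximum tight. Our estimates lose factors $N^{o(1)}$, so they determine $\E\M$ only up to $o(\log N)$, and they do not identify the extremal process. It seems plausible that the maximum becomes tight once the Gaussian shift is subtracted. We do not prove this.

\section{Some properties of Gaussian fields}

Constants $c,C>0$ may depend on $r$, locally uniformly, and change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. A Gaussian vector \emph{of variance $v$} has independent centered coordinates of variance $v$. We set
\[
\theta(q)=q\xi'(q)-\xi(q)=\frac q{1-q}-\tau(q)=\frac{q^2}2+\frac{2q^3}3+\cdots,\qquad f(h)=h-\log(1+h).
\]
We write $H=\sum_{p\geq 2} H_p$ with $H_p$ homogeneous of degree $p$. Then $H_2(y)=\frac N2\,y\cdot Ay$, where $A$ is a GOE matrix with off-diagonal variance $1/N$. We use the standard fact that, on a fixed smaller ball, $H$ and its first two derivatives are bounded by $CN$ outside an event of probability $e^{-cN}$, with Gaussian tails beyond. It allows us to replace a one-parameter family of spheres by $N^C$ of them.

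\subsection{Inequalities}
We use Slepian's inequality in the following form. Suppose that two centered Gaussian fields have equal variances and that the first has larger covariances. Then, after the same function is added to both, the supremum of the first is stochastically smaller.

We also use Kahane's formula \cite{Ka}. Let $F_0,F_1$ be independent centered Gaussian fields with covariances $C_0,C_1$, let $F_t=\sqrt{t}F_1+\sqrt{1-t}F_0$, and let $Z_t$ be the total mass of $\mu_t=e^{F_t-\E F_t^2/2}\mu$. Then
\begin{equation}\label{kahane}
\frac{d}{dt}\E\phi(Z_t)=\frac12\E\Big[\phi''(Z_t)\iint (C_1-C_0)\,d\mu_t\,d\mu_t\Big].
\end{equation}

By Ehrhard's inequality \cite{Eh}, a convex function $F$ of a Gaussian field has the law of $\varphi(\cN)$ with $\varphi$ convex and nondecreasing. In particular
\begin{equation}\label{median}
\PP[F\le \E F]\ge\tfrac12 .
\end{equation}

\begin{lem}\label{corr}
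Let $\mathsf g$ be a standard Gaussian vector in a countable product of Euclidean spaces, on each of which a compact group acts orthogonally. Let $\bar{\mathsf g}$ be its projection on the fixed vectors. If $\mathcal K_1,\dots,\mathcal K_n$ are convex invariant events, then $\PP[\bigcap_i\mathcal K_i\mid\bar{\mathsf g}]\ge\prod_i\PP[\mathcal K_i\mid\bar{\mathsf g}]$.
\end{lem}

\begin{proof}
After conditioning we may assume that $0$ is the only fixed vector. Every invariant set then has Gaussian barycenter $0$. Theorem 1.1 of \cite{NT}, which extends Royen's correlation inequality, states that two convex sets in $\R^d$ with the same Gaussian barycenter are positively correlated. In finite dimension the claim follows by induction, since intersections remain convex and invariant. Integrating over level sets extends it to invariant log-concave functions. The conditional probabilities of the $\mathcal K_i$ given the first $d$ factors are such functions, by Pr\'ekopa's theorem. Let $d\to\infty$.
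\end{proof}

An \emph{integrated Brownian motion} is a process $I(x)=\int_0^xW(y)\,dy$, with $W$ a standard Brownian motion.

\begin{lem}\label{sinai}
If $\delta_M\to0$ as $M\to\infty$, then $\PP[I(x)\le\delta_Mx^{3/2}\text{ for }1\le x\le M]=M^{-1/4+o(1)}$.
\end{lem}

\begin{proof}
Sinai \cite{Si} proved that $\PP[I\le1\text{ on }[0,M]]$ is of order $M^{-1/4}$. By Slepian's inequality this probability is at least $c\,\PP[I\le0\text{ on }[1,M]]$. On $[1,M]$, the boundaries $1$, $0$ and $\delta_Mx^{3/2}$ differ by Cameron-Martin shifts of squared norm $o(\log M)$. By H\"older's inequality such shifts do not change the exponent.
\end{proof}

\begin{lem}\label{annealed}
Let $F$ be a centered Gaussian field on $\{|z|^2=t\}\subset\R^n$ with covariance $N\chi(z\cdot z')$, where $\chi$ is a power series with nonnegative coefficients. Let $\mathsf A$ be a symmetric matrix and $\ell>\lambda_{\max}(\mathsf A)$. Then
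\[
\log\E\exp\max_z\Big(F(z)+\frac N2z\cdot\mathsf Az\Big)\le\frac N2\big(\ell t+\chi(t)\big)+\frac12\log\frac{\det(\ell+\chi'(t)-\mathsf A)}{\det(\ell-\mathsf A)} .
\]
\end{lem}

\begin{proof}
On $[-t,t]$, $\chi$ lies above its tangent at $t$. By Slepian's inequality, the sum of $F$ and an independent Gaussian constant of variance $N(t\chi'(t)-\chi(t))$ may be replaced by $g\cdot z$, with $g$ of variance $N\chi'(t)$. For $\lambda=\ell+\chi'(t)$,
\begin{equation}\label{lagrange}
g\cdot z+\frac N2z\cdot\mathsf Az\le\frac{N\lambda t}2+\frac1{2N}\,g\cdot(\lambda-\mathsf A)^{-1}g .
\end{equation}
Exponentiate and integrate over $g$.
\end{proof}

For $n\le N$, $\mathsf A=0$, $\ell=1$ and $\chi(q)=\xi(q)+h^2q$, the lemma gives
\begin{equation}\label{ann}
\log\E\exp\max F\le N\tau(t)+Nh^2/2 .
\end{equation}
In particular $\E e^{\M_s}\le1$ for all $s$.

\subsection{Random matrices}
Let $\lambda_1>\dots>\lambda_N$ be the eigenvalues of $A$, and let $\mu_{sc}$ be the semicircle law on $[-2,2]$. If $\ell=\mathfrak m+1/\mathfrak m$ with $0<\mathfrak m\le1$, then
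\begin{equation}\label{sc}
\int\frac{\mu_{sc}(dx)}{\ell-x}=\mathfrak m,\qquad\int\log(\ell-x)\,\mu_{sc}(dx)=\frac{\mathfrak m^2}2-\log \mathfrak m .
\end{equation}
\emph{Rigidity} \cite{EYY} is the statement that for every $\ve>0$, w.o.p., each $\lambda_i$ lies within $N^{-2/3+\ve}\min(i,N+1-i)^{-1/3}$ of the corresponding quantile of $\mu_{sc}$. Consequently the eigenvalue counting function is within $N^{o(1)}$ of that of $N\mu_{sc}$. By \cite{LR}, for $1\le v\le N^{2/3}$,
\begin{equation}\label{LR}
ce^{-Cv^{3/2}}\le\PP[\lambda_1\ge2+vN^{-2/3}]\le Ce^{-cv^{3/2}} .
\end{equation}
Finally, for $N^{-2/3+\ve}\le\ell-2\le1$,
\begin{equation}\label{logdet}
\E\log|\det(\ell-A)|=N\int\log(\ell-x)\,\mu_{sc}(dx)+\frac14\log(\ell-2)+O(1).
\end{equation}
To see this, let $S=N^{-1}\tr(\ell-A)^{-1}$, after adding $iN^{-10}$ to $\ell$. Gaussian integration by parts gives $\E[\ell S-1-S^2+S'/N]=0$, that is, $\sqrt{\ell^2-4}\,\E(S-\mathfrak m)=\E(S-\mathfrak m)^2-\E S'/N$. By rigidity,
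\[
N\,\E(S-\mathfrak m)=\frac{\mathfrak m}{\ell^2-4}+O\big(N^{-1+o(1)}(\ell-2)^{-5/2}\big).
\]
Integrate this up to $\ell=3$, where \eqref{logdet} is classical \cite{Jo}. By scaling, rigidity and \eqref{logdet} also hold for a minor of $A$ of size $N-1$.

\subsection{The pinned field}
Let $\sigma=(\sqrt r,0,\dots,0)$. The \emph{pinned field} $\cP$ is $\cE$ conditioned on $\cE(\sigma)=0$ and $\nabla\cE(\sigma)=0$. We use the coordinates $y=(a,\sqrt{1-a^2}\,z)$ with $z\in\R^{N-1}$, and we set
\[
\Gamma(a,a')=\frac{\sqrt{(1-a^2)(1-a'^2)}}{1-aa'},\qquad h(a)=\frac{a(\sqrt r-a)}{1-a\sqrt r}.
\]
Note that $\tau(|y|^2)=\tau(a^2)+\tau(|z|^2)$. In covariance formulas, a prime on $h$, $t$ or $\rho$ means evaluation at $a'$. For $|m|^2=s$, the vector $(H(m),m\cdot\nabla H(m))$ has covariance $NK(s)$, where
\[
K(s)=\begin{pmatrix}\xi(s)&s\xi'(s)\\ s\xi'(s)&s\xi'(s)+s^2\xi''(s)\end{pmatrix}.
\]

\begin{lem}\label{pinned}
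We have
\[
\cP(a,z)=X(a)-Nf(h(a))+g(a)\cdot z+U(a,z)-N\tau(|z|^2),
\]
where $X,g,U$ are independent centered Gaussian fields. The covariance of $U$ is $N\xi(\Gamma\,z\cdot z')$. The coordinates of $g$ are independent, with covariance $N\Gamma hh'$. The process $X$ is the one with covariance $N\tau(aa')$, conditioned to have double zeros at $0$ and $\sqrt r$.
\end{lem}

\begin{proof}
The field $H$ is the field of covariance $N\tau(y\cdot y')$ conditioned to have zero gradient at $0$, and
\[
\tau(y\cdot y')=\tau(aa')+\Gamma\,z\cdot z'+\xi(\Gamma\,z\cdot z').
\]
This splits the field into three independent parts. The conditionings at $0$ and $\sigma$ involve only the first two. Conditioning a process of covariance $\Gamma$ to vanish at $b$ multiplies the covariance by $\frac{a-b}{1-ab}\cdot\frac{a'-b}{1-a'b}$. Doing this at $b=0$ and $b=\sqrt r$ gives the law of $g$.

The pinned values of $(H(\sigma),\sigma\cdot\nabla H(\sigma))$ are
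\begin{equation}\label{xstar}
x^*=N\Big(\tau(r),\frac{2r}{1-r}\Big)=NK(r)\Big(1,\frac{1-r}r\Big).
\end{equation}
Hence the conditional mean of $H(y)$ is $N[\xi(q)+\frac{1-r}rq\xi'(q)]$, with $q=a\sqrt r$. This equals $N[\tau(q)-h]$. Since $(1-a^2)/(1-q)=1+h$, subtracting $N\tau(a^2)$ leaves $-Nf(h)$.
\end{proof}

In these coordinates the sphere $|y|^2=r$ is $|z|^2=t(a)$, and the set of ancestors of $\sigma$ is $|z|^2=\rho(a)$ with $0\le a\le\sqrt r$, where
\[
t(a)=\frac{r-a^2}{1-a^2},\qquad\rho(a)=\frac{a(\sqrt r-a)}{1-a^2}=\frac h{1+h}\le t(a).
\]
Thus $\xi'(\rho)=h$. We define
\[
G(a)=\max_{|z|^2=t(a)}\cP(a,z),\qquad T(a)=\max_{|z|^2=\rho(a)}\cP(a,z).
\]

We now describe the field seen from a local maximum. If the pinned values \eqref{xstar} are changed by $(u,\frac r{1-r}V)$, the mean changes by $u\phi_0(a)+V\phi_1(a)$. The functions $\phi_0,\phi_1$ are smooth and do not depend on $N$. They satisfy
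\begin{equation}\label{phi}
\begin{aligned}
&|\phi_0|+|\phi_1|\le Ch^2&&\text{for }-\sqrt r\le a\le\sqrt r/2,\\
&|\phi_0-1|+|\phi_1+c_0t|\le Ch^2&&\text{for }\sqrt r/2\le a\le\sqrt r,
\end{aligned}
\end{equation}
for some $c_0>0$. In the second range $t$ and $h$ are comparable.

The quadratic part of $U(\sqrt r,\cdot)$ is $\frac N2z\cdot B_0z$, where $B_0$ is distributed as a minor of $A$. The field $\cP-\frac N2\Gamma(a,\sqrt r)^2z\cdot B_0z$ is independent of $B_0$. Let $\lambda_1>\dots>\lambda_N$ be a GOE spectrum, let $V=N(\lambda_1-2)$, and let $B$ be a rotation invariant matrix with eigenvalues $\lambda_2,\dots,\lambda_N$. We may couple $(V,B)$ with $B_0$ in any way, provided the triple is independent of the field just mentioned. Set
\begin{equation}\label{palm}
\cP^u=\cP+u\phi_0(a)+V\phi_1(a)+\frac N2\Gamma(a,\sqrt r)^2\,z\cdot(B-B_0)z .
\end{equation}

\begin{lem}\label{KR}
For every rotation invariant set $\mathcal A$ of fields,
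\[
\PP[\M\in du,\ \cE\in\mathcal A]=\frac{c_re^{-u}}{\sqrt N}\,\E\Big[e^{-D};\ \max_{|y|^2=r}\cP^u\le u,\ \cP^u\in\mathcal A\Big]du,
\]
where $-Cu^2/N\le D\le C(u^2+V^2)/N$.
\end{lem}

\begin{proof}
The maximizer is almost surely unique. We count it by the Kac-Rice formula \cite{AW}, as in \cite{ABC}. Let $x=(H(\sigma),\sigma\cdot\nabla H(\sigma))=x^*+\delta$, with $\delta=(u,\frac r{1-r}V)$, and put $\lambda=2+V/N$. The tangential gradient has variance $N\xi'(r)$. The Hessian on the sphere is $\frac N{1-r}(B_0-\lambda)$. With $\kappa_N=|S^{N-1}|(N/2\pi)^{(N-1)/2}$, the intensity of local maxima is therefore
\[
c\,\kappa_N(1-r)^{-N/2}\det(\lambda-B_0)\mathbf 1_{B_0<\lambda}\,e^{-x\cdot K(r)^{-1}x/2N}\,du\,d\lambda\,\PP(dB_0).
\]
The same formula, applied to $H_2$ on the unit sphere, shows that $(\lambda_1,B)$ has the law
\begin{equation}\label{topeig}
\tfrac12\kappa_N\sqrt{N/4\pi}\,\det(\lambda-B_0)\mathbf 1_{B_0<\lambda}\,e^{-N\lambda^2/4}\,d\lambda\,\PP(dB_0).
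\end{equation}
By \eqref{xstar},
\[
\frac{x\cdot K^{-1}x}{2N}-\frac{N\lambda^2}4=\frac N2\tau(r)+u+D,\qquad D=\frac{\delta\cdot K^{-1}\delta}{2N}-\frac{V^2}{4N}.
\]
This gives the formula. The coefficient of $V^2$ in $D$ is positive, because $\det K<2r^2\xi\xi''$, which follows from $\xi'(r)\le r\xi''(r)$. The bounds on $D$ follow.
\end{proof}

\section{The ground state -- proofs}\label{sec_main}

In this section we deduce Theorem \ref{main} from Theorems \ref{upper} and \ref{lower}. We first exhibit the Gaussian shift. We do so by transporting the eigenvalues of $A$, in the manner of \cite{Jo}.

\begin{lem}\label{shift}
Assume that $\E\M\ge-L$. Fix $\kappa\in\R$ and a small $\ve>0$. There is a random field whose law has relative entropy $(\frac{\kappa^2}{12}+O(\ve))L$ with respect to that of $\cE$, and whose maximum $\M^\kappa$ on $\{|y|^2=r\}$ satisfies
\[
\E\M^\kappa=\E\M+\Big(\frac\kappa6+O(\ve)\Big)L,\qquad\E(\M^\kappa-N^{2\ve})_+\to0 .
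\]
\end{lem}

\begin{proof}
Let $\eta=N^{-2/3+20\ve}$ and $\ell=2+N^{-2/3+\ve}$. Let $\psi(x)=\frac\pi2(2+\eta-x)^{-1/2}$ for $x\le\ell$, and extend $\psi$ smoothly with $|\psi|\le C\eta^{-1/2}$ and $|\psi'|\le C\eta^{-3/2}$. The new field is obtained by replacing $A$ with $A_\kappa=A+\frac\kappa N\psi(A)$.

\emph{The entropy.} The eigenvalues have density proportional to $e^{-N\sum\lambda_i^2/4}\prod_{i<j}|\lambda_i-\lambda_j|$. Write $\psi[x,y]$ for the difference quotient, with $\psi[x,x]=\psi'(x)$. By a change of variables the entropy is the expectation of
\[
\frac N4\sum_i\Big[\big(\lambda_i+\tfrac\kappa N\psi(\lambda_i)\big)^2-\lambda_i^2\Big]-\sum_{i\le j}\log\Big(1+\frac\kappa N\psi[\lambda_i,\lambda_j]\Big).
\]
Since $\psi'/N\to0$ uniformly, we may expand to second order. The first-order term has mean zero, because the entropy is nonnegative for both signs of $\kappa$. By rigidity the entropy equals
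\[
(1+o(1))\frac{\kappa^2}4\iint\psi[x,y]^2\,d\mu_{sc}\,d\mu_{sc}+O(1).
\]
In the variables $\alpha=\sqrt{2+\eta-x}$ and $\beta=\sqrt{2+\eta-y}$, the integrand is at most $(\alpha+\beta)^{-2}d\alpha\,d\beta$, and it is asymptotic to this for $\sqrt\eta\ll\alpha,\beta\ll1$. So the integral is $(\frac12+o(1))\log\frac1\eta=(\frac13+O(\ve))L$.

\emph{The maximum.} We now let $\kappa$ range over $|\kappa|\le N^{2\ve}$. W.o.p.\ $|\kappa\psi(\lambda_i)|/N\le CN^{-9\ve}(\ell-\lambda_i)$ for all $i$. Apply Lemma \ref{annealed} conditionally on $A$, with $\chi(q)=\xi(q)-q^2/2$ and $v=\chi'(r)=r^2/(1-r)$:
\[
\log\E[e^{\M^\kappa}\mid A]\le\frac N2\big(\ell r+\chi(r)\big)-N\tau(r)+\frac12\log\frac{\det(\ell+v-A_\kappa)}{\det(\ell-A_\kappa)} .
\]
Suppose first that $\kappa=0$ and that the spectrum is replaced by $N\mu_{sc}$. Since $2+v=(1-r)+(1-r)^{-1}$, \eqref{sc} shows that the right side vanishes at $\ell=2$ and has derivative $O(N\sqrt{\ell-2})$. It is thus $O(N^{3\ve/2})$. Now use rigidity and expand the logarithms in $\kappa$. The quadratic terms sum to $O(N^{-7\ve}L)$. We obtain, w.o.p.,
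\begin{equation}\label{condA}
\log\E[e^{\M^\kappa}\mid A]\le\kappa d_N+CN^{3\ve/2},
\end{equation}
where
\[
d_N=\frac12\int\psi(x)\Big(\frac1{\ell-x}-\frac1{\ell+v-x}\Big)d\mu_{sc}=\frac14\log\frac1\eta+O(1)=\Big(\frac16+O(\ve)\Big)L .
\]
The function $\kappa\mapsto\E\M^\kappa-\kappa d_N$ is convex. It is at most $CN^{3\ve/2}$ on $[-N^{2\ve},N^{2\ve}]$, and at least $-L$ at $0$. Its slope on bounded sets is therefore $O(N^{-\ve/2})$. This gives $\E\M^\kappa$. The last claim follows from \eqref{condA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The variable $\M$ is a convex function of $H$ and has a density. So $\M=\varphi_N(\cN)$, where $\varphi_N$ is convex and increasing and $\cN$ is a function of $\M$. Put $\Psi_N(y)=\varphi_N(y\sqrt L)/L$ and $y_0=1/\sqrt6$. Theorems \ref{upper} and \ref{lower} say that $\Psi_N(y)\to\frac{y^2}2-\frac23$ for $y>y_0$. By convexity and monotonicity, every subsequence has a further subsequence along which $\Psi_N$ converges on $\R$. The limit $\Psi$ lies above its right tangent at $y_0$:
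\begin{equation}\label{tangent}
\Psi(y)\ge\frac y{\sqrt6}-\frac34\quad\text{for all }y,\text{ with equality at }y_0 .
\end{equation}
The slope of $\varphi_N$ is at most $C\sqrt L$ on $(-\infty,\sqrt L]$. Also $\varphi_N(x)\le Cx^2$ for $x\ge1$, because $\E e^\M\le1$. Hence
\begin{equation}\label{ui}
|\varphi_N(x)-\varphi_N(0)|\le C\sqrt L\,(|x|+x^2).
\end{equation}
In particular $\E\M/L\to\Psi(0)\ge-\frac34$, and Lemma \ref{shift} applies.

Take $\kappa=1$. By the entropy inequality and Theorem \ref{upper},
\[
\E\min(\M^1,N^{2\ve})\le\Big(\frac1{12}+O(\ve)\Big)L+\log\E e^{\min(\M,N^{2\ve})}\le\Big(\frac1{12}-\frac23+O(\ve)\Big)L .
\]
Thus $\Psi(0)+\frac16\le-\frac7{12}$, and so $\Psi(0)=-\frac34$.

Next take $\kappa<0$. Under a law of relative entropy $\mathsf h$, the mean of $\cN$ is at least $-\sqrt{2\mathsf h}$, again by the entropy inequality. Jensen's inequality gives $\E\M^\kappa\ge\varphi_N(-\sqrt{2\mathsf h})$. In the limit, $\Psi(\kappa/\sqrt6)\le-\frac34+\frac\kappa6$.

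By convexity, equality holds in \eqref{tangent} for all $y\le y_0$. This identifies $\Psi$, and the large deviations follow because $\mathcal J(\Psi(y))=y^2/2$. Since $\Psi$ is linear near $0$, the derivatives of the convex functions $\Psi_N$ converge to $1/\sqrt6$ uniformly near $0$. Hence $(\varphi_N(x)-\varphi_N(0))/\sqrt{L/6}\to x$ for every $x$. Together with \eqref{ui}, this gives the variance and the central limit theorem.
\end{proof}

\section{The ancestors}

\subsection{Integrated Brownian motion}
On $[0,\sqrt r]$, the function $h$ is comparable to the distance to the nearer end.

\begin{prop}\label{ancestors}
Let $a_1,\dots,a_n\in(0,\sqrt r)$ with $n\le L^4$, and let $h_i=h(a_i)$. On an extension of the probability space there are independent integrated Brownian motions $I^-,I^+$ such that
\[
T(a_i)\ge\sqrt N\,I^\pm(h_i)-\mathsf e_i,\qquad\|\mathsf e_i\|_p\le C_p\big(nN^{1/3}h_i+\sqrt Nh_i^2\big)\quad\text{for all }p<\infty.
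\]
Here the sign is $-$ if $a_i\le\sqrt r/2$, and $+$ otherwise.
\end{prop}

The proof constructs ancestors by descending from $\sigma$ to the origin, revealing one gradient at each step. It is related to the conditioning method of Bolthausen \cite{Bo} and to the paths with orthogonal increments of Subag \cite{Su}.

\begin{proof}
\emph{States.} Let $\cV$ be a linear subspace and $m\in\cV$. The \emph{jet} $\mathsf J$ consists of the value and the gradient of $H|_\cV$ at $m$. Put $\Theta=(\alpha,b)=\Cov(\mathsf J)^{-1}\mathsf J$, so that
\[
\E[H(y)\mid\mathsf J]=N\big[\alpha\,\xi(y\cdot m)+\xi'(y\cdot m)\,b\cdot y\big],\qquad y\in\cV .
\]
A field on $\cV$ is \emph{in state} $(m,\Theta)$ if it has the corresponding conditional law. Write $s=|m|^2$, $w=1/s$ and $b=\beta m+b^\perp$ with $b^\perp\perp m$. Without conditioning, $(\alpha,\beta)$ has covariance $K(s)^{-1}/N$, and $b^\perp$ is independent of it with variance $1/(N\xi'(s))=(w-1)/N$. Let $\mathbf k(s)=(\xi(s),s\xi'(s))$. Since $\tau(s)=\xi(s)+(w-1)s\xi'(s)$,
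\begin{equation}\label{energy}
\cE(m)=N\,\mathbf k(s)\cdot(\alpha-1,\ \beta-w+1).
\end{equation}
By \eqref{xstar}, the pinned field corresponds to $\cV=\R^N$, $m=\sigma$, $\alpha=1$, $\beta=w-1$ and $b^\perp=0$.

\emph{One step.} Let $\Delta>0$ and $1/s'=w'=w+\Delta$. Let $e\in\cV\cap m^\perp$ be a unit vector with $b^\perp=|b^\perp|e$. Set
\[
m'=\frac{s'}sm+s'\sqrt\Delta\,e,\qquad\cV'=\cV\cap(m-m')^\perp .
\]
Then $|m'|^2=m'\cdot m=s'$, so $m'\in\cV'$. Moreover $y\cdot m=y\cdot m'$ for $y\in\cV'$.

Let $\mathsf J'$ and $\Theta'$ refer to $(\cV',m')$. On $\cV'$, the covariances of $H(y)$ with $\mathsf J$ are linear combinations of its covariances with $\mathsf J'$. Hence, given $(\mathsf J,\mathsf J')$, the field on $\cV'$ is in state $(m',\Theta')$. The projection of $b$ on $\cV'$ is $(\beta+\sqrt\Delta\,b\cdot e)m'$. So the conditional mean of $(\alpha',\beta',b'^\perp)$ given $\mathsf J$ is $(\alpha,\beta+\sqrt\Delta\,b\cdot e,0)$. The conditional covariance is the unconditional one minus that of the conditional mean, computed for fixed $e$. Therefore, given the past:
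\begin{itemize}
\item $b'^\perp$ is a Gaussian vector of variance $\Delta/N$, in dimension $\dim\cV-2$;
\item independently, $(\alpha',\beta')-(\alpha,\beta+\sqrt\Delta\,|b^\perp|)$ is centered Gaussian with covariance
\[
\frac1N\Big[K(s')^{-1}-K(s)^{-1}-\Delta(w-1)P\Big]=\frac1N\Big[\Sigma(s')-\Sigma(s)+\frac{\Delta^2}2P\Big].
\]
\end{itemize}
Here $P=\operatorname{diag}(0,1)$ and $\Sigma(s)=K(s)^{-1}-\frac12(w-1)^2P$.

\emph{The Gaussian part.} We have $2\xi'(s)^2-K_{22}(s)=s^3/(1-s)^2$. The Sherman-Morrison formula then gives
\[
\Sigma(s)^{-1}=\begin{pmatrix}\tau(s)&\frac{2s}{1-s}\\[2pt] \frac{2s}{1-s}&\frac{2s(2-s)}{(1-s)^2}\end{pmatrix}=\Cov(\mathsf G_s),\qquad\mathsf G_s=\int_0^s\Big(\frac1{(1-x)^{1/2}},\frac2{(1-x)^{3/2}}\Big)dW(x),
\]
with $W$ a Brownian motion. In particular $\Sigma$ is decreasing. So the accumulated Gaussian increments split into a martingale of covariance $(\Sigma(s)-\Sigma(r))/N$ and an independent noise in $\beta$ of variance $\sum\Delta^2/2N$. The martingale contributes $\sqrt N\zeta(s)$ to \eqref{energy}, where for $s_1\le s_2$
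\[
\E\zeta(s_1)\zeta(s_2)=\mathbf k(s_1)\cdot\big(\Sigma(s_2)-\Sigma(r)\big)\mathbf k(s_2).
\]
Let $\zeta_0(s)=\int_0^s(s-x)(1-x)^{-3/2}dW(x)$. The components of $\mathsf G_s$ span the same space as $\zeta_0(s)$ and $\zeta_0'(s)$, and $\E\zeta_0(s_1)\mathsf G_{s_2}=\mathbf k(s_1)$. We may therefore take $\zeta=\zeta_0-\E[\zeta_0\mid\mathsf G_r]$.

This process has double zeros at $0$ and $r$. Its second derivative differs from $(1-x)^{-3/2}\dot W$ by a smooth Gaussian process. Integrating twice from either end, we get in every $L^p$
\[
\zeta(s)=I^-(s)+O(s^2),\qquad\zeta(s)=I^+\Big(\frac{r-s}{1-r}\Big)+O((r-s)^2),
\]
for $s\le r/2$ and $s\ge r/2$ respectively. The integrated Brownian motions $I^\pm$ are built from the increments of $W$ on the two halves of $[0,r]$, and continued independently. For $s=a\sqrt r$ we have $h=\frac{s(r-s)}{r(1-s)}$. Hence $\zeta(s)=I^\pm(h)+O(h^2)$.

\emph{The choice of the steps.} Starting from $w_0=1/r$, we visit the values $1/(a_i\sqrt r)$ in increasing order. Between two consecutive values we make $n_0=\lceil N^{1/3}\rceil$ steps, the $j$-th of size proportional to $\sin^2(\pi j/(n_0+1))$. All points visited satisfy $m\cdot\sigma=|m|^2$, so they are ancestors.

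Number the steps consecutively, put $\Delta_0=0$, and suppose that $w=1/(a_i\sqrt r)$ is reached at step $J$. Before step $j\ge2$ we have $|b^\perp|=\sqrt{\Delta_{j-1}/N}\,\chi_j$, where the $\chi_j$ are independent $\chi$-variables with $N-j$ degrees of freedom. Apart from the Gaussian increments, $\beta-w+1$ equals
\[
\sum_{2\le j\le J}\sqrt{\Delta_{j-1}\Delta_j}\Big(\frac{\chi_j}{\sqrt N}-1\Big)-\frac12\sum_{1\le j\le J}\big(\sqrt{\Delta_j}-\sqrt{\Delta_{j-1}}\big)^2-\frac{\Delta_J}2 .
\]
The last two terms are $O((w-w_0)n_0^{-2})$. The first has mean $O((w-w_0)nn_0/N)$. Its fluctuation, like the extra noise in $\beta$, has $L^p$ norm of order $(\sum\Delta_j^2/N)^{1/2}=O((w-w_0)(Nn_0)^{-1/2})$. The total error in $\beta$ is thus $O(nN^{-2/3}(w-w_0))$. Since $s\xi'(s)(w-w_0)=h$, its contribution to \eqref{energy} is $O(nN^{1/3}h_i)$.
\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{upper}]
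Let $\mathcal A$ be the set of fields bounded above by $2N^\ve$ on $\{|y|^2\le r\}$. Since $\E e^{\M_s}\le1$, a grid of radii gives $\PP[\cE\notin\mathcal A]\le N^Ce^{-2N^\ve}$, which is negligible. By Lemma \ref{KR} it suffices to show that
\begin{equation}\label{goal}
\PP[\cP^u\in\mathcal A]\le N^{-1/6+C\ve}\qquad\text{for }|u|\le2N^\ve .
\end{equation}
Couple $B$ and $B_0$ so that they have the same eigenvectors, in the same order. By rigidity, $\|B-B_0\|\le N^{-2/3+\ve}$ and $|V|\le N^{1/3+\ve}$ w.o.p. On the ancestors, $|z|^2\le h$ and $|\phi_1|\le Ch$. So, w.o.p., $\cP^u\in\mathcal A$ implies
\[
T(a)\le CN^\ve+CN^{1/3+\ve}h(a)\qquad\text{for all }a .
\]
At each end of $[0,\sqrt r]$, choose points whose values of $h$ form a geometric sequence of ratio $1+L^{-2}$ from $N^{-1/3+4\ve}$ to $N^{-\ve}$. By Proposition \ref{ancestors}, the last display implies, w.o.p., that $I^\pm(h_i)\le N^{-\ve/3}h_i^{3/2}$ at all these points.

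W.o.p.\ the derivative of $I^\pm$ is at most $L\sqrt h$ in absolute value on this range. Hence $I^\pm(h)\le3L^{-1}h^{3/2}$ on the whole range. By scaling, independence and Lemma \ref{sinai}, this has probability at most $(N^{1/3-5\ve})^{-1/2+o(1)}$. This proves \eqref{goal}.
\end{proof}

\section{The competitors}

To prove Theorem \ref{lower} we bound $G$ from above. Let $\bar U$ be the average of $U$ over the rotations of $z$, regarded on the sphere as a function of $a$. Its covariance is $\sum_{j\ge1}c_{j,N}(\Gamma^2tt')^j$ with $0\le c_{j,N}\le C$. Hence $\sup|\bar U|/t$ has Gaussian tails, uniformly in $N$. Put
\[
G^\circ=G-X-\bar U .
\]
The processes $G^\circ$, $X$ and $\bar U$ are independent. By Lemma \ref{corr}, events which impose upper bounds on $G^\circ$ are positively correlated.

Let $h_0=N^{-1/3}L^{0.7}$. We treat separately the \emph{bands} where $h\ge h_0$, the \emph{cap} around $\sigma$ where $h\le h_0$, and the \emph{equator}, where $a$ is near $0$ and $|h|\le h_0$. The decimal exponents of $L$ are not optimized.

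\subsection{The bands}
The next lemma is a one-step Guerra bound \cite{Gu}, in the form of \cite{ASS}, for many bands at once. Let $Y$ and $g_0$ be centered Gaussian processes on $(0,\sqrt r)$, independent of each other and of $\cP$. The covariance of $Y$ is $N\theta(\sqrt{\rho\rho'})$. The process $g_0$ has $N-1$ independent coordinates of covariance $N\Gamma\xi'(\sqrt{\rho\rho'})$. Then
\[
\gamma=\frac{g+g_0}{\sqrt{Nh(1+h)}}
\]
has variance one. Put $G^+=\max(G,T)$.

\begin{lem}\label{guerra}
For every interval $J\subset(0,\sqrt r)$ on which $h\ge1/N$,
\[
\E\sup_J\frac{G^+-X+Y}h\le\E\sup_J\frac{|\gamma|^2-N}2+\frac{CL}{\inf_Jh} .
\]
\end{lem}

\begin{proof}
We may restrict $a$ to a grid of $N^C$ points. For each of them we have two spheres $|z|^2=t$, with $t\in\{t(a),\rho(a)\}$. To each sphere attach an independent Poisson process $(\mathsf p_j)$ of intensity $e^{-x}dx$. Mark its points with independent Gaussian variables $Y_j$ of variance $N(\theta(t)-\theta(\rho))$ and vectors $g_j$ of variance $Nv$, where $v=\xi'(t)-\xi'(\rho)$. For i.i.d.\ marks $F_j$, the variable $\sup_j(\mathsf p_j+F_j)-\log\E e^{F_1}$ is standard Gumbel.

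Compare the two fields
\[
h^{-1}\big[U(a,z)+Y(a)+Y_j\big]\qquad\text{and}\qquad h^{-1}\big[g_0(a)+g_j\big]\cdot z .
\]
Since $\xi$ is convex on $(-1,1)$, we have $\xi(R)+\theta(x)\ge\xi'(x)R$, with equality at $R=x$. Take $R=\Gamma z\cdot z'$. Take $x=t$ for two indices with the same Poisson point, and $x=\sqrt{\rho\rho'}$ otherwise. This shows that the variances agree and that the first field has larger covariances. We apply Slepian's inequality, conditionally on $g$ and the Poisson points, after adding to both fields
\[
h^{-1}\Big[\mathsf p_j+g\cdot z-Nf(h)-N\tau(t)-\frac N2\big(\theta(t)-\theta(\rho)\big)\Big].
\]
On each sphere, the first supremum is $h^{-1}[\max\cP-X+Y]$ plus $h^{-1}$ times a Gumbel variable. For the second, use \eqref{lagrange} with $\mathsf A=0$ and $\lambda=1/(1-t)$, so that $\lambda-v=1+h$. Up to a Gumbel variable, $h$ times the second supremum is at most
\begin{equation}\label{value}
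\frac{|g+g_0|^2}{2N(1+h)}+\frac N2\Big[\log\frac\lambda{1+h}+\lambda t-2f(h)-2\tau(t)-\theta(t)+\theta(\rho)\Big]=\frac h2\big(|\gamma|^2-N\big).
\end{equation}
Here we used $\theta(t)=\lambda t-\tau(t)$ and $\theta(\rho)=f(h)$. The largest absolute value of the Gumbel variables has mean $O(L)$.
\end{proof}

On short intervals, this upper bound and the lower bound of Proposition \ref{ancestors} agree to first order. This forces the band maxima to stay below the integrated Brownian motion, up to a small error.

\begin{lem}\label{blocks}
Fix $M>1$ and $\varsigma>0$. Let $J$ be an interval near one end of $(0,\sqrt r)$ on which $h$ ranges over $[h_*,Mh_*]$. If $N\to\infty$ and $h_*\to0$ with $h_*\ge h_0$, then
\[
\liminf\PP\big[G^\circ\le-\varsigma\sqrt{Nh^3}\text{ on }J\big]\ge\PP\big[I(x)\le-2\varsigma x^{3/2}\text{ for }1\le x\le M\big].
\]
\end{lem}

\begin{proof}
Parametrize $J$ by $x=h/h_*$, and put $\mathcal G(x)=(G^+-X+Y)/(h\sqrt{Nh_*})$. Divide $[1,M]$ into intervals $[x_i,x_{i+1}]$ of fixed length $\delta$.

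Apart from the smooth factor $\Gamma$, the covariance of $g+g_0$ is $N(\sqrt{\rho\rho'}+\rho\rho'+hh'+\cdots)$. Thus, to leading order, a coordinate of $\gamma$ is $\cN_1+\sqrt h\,(\cN_2+\cN_3)$. The derivative $\dot\gamma=d\gamma/dh$ therefore has variance $(1+o(1))/2h$. It is independent of $\gamma$ at the same point, so $\E(\gamma\cdot\dot\gamma)_+\le(1+o(1))\sqrt{N/4\pi h}$. Since $L/\sqrt{Nh_*^3}\to0$, Lemma \ref{guerra} gives
\begin{equation}\label{short}
\E\sup_{[x_i,x_{i+1}]}\mathcal G\le\int_{x_i}^{x_{i+1}}\frac{dx}{\sqrt{4\pi x}}+o(1).
\end{equation}

The series for $\theta$ shows that $Y/(h\sqrt{Nh_*})=\mathsf Y+\sqrt{2x/3}\,\cN+o(1)$ in $L^1$, uniformly in $x$. Here $\mathsf Y$ is centered and does not depend on $x$. By Proposition \ref{ancestors}, $\mathcal G(x_i)\ge\mathsf Y+\mathcal Z(x_i)-o(1)$ with an error small in $L^1$, where
\[
\mathcal Z(x)=\frac{I(x)}x+\sqrt{\frac{2x}3}\,\cN
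\]
and $I$ is independent of $\cN$. The derivative of $\mathcal Z$ has variance $\frac1{3x}+\frac1{6x}=\frac1{2x}$. Hence
\[
\E\max\big(\mathcal Z(x_i),\mathcal Z(x_{i+1})\big)=\frac\delta{\sqrt{4\pi x_i}}+o(\delta),
\]
which matches \eqref{short}.

So the differences $\sup_{[x_i,x_{i+1}]}\mathcal G-\mathsf Y-\max(\mathcal Z(x_i),\mathcal Z(x_{i+1}))$ are nonnegative up to $o(1)$ in $L^1$, and their means are at most $o(\delta)+o(1)$. The sum of their absolute values tends to $0$ in $L^1$ as $N\to\infty$ and then $\delta\to0$. By continuity of $\mathcal Z$, for every $\varsigma>0$ we get with probability tending to one
\[
G^+-X\le\sqrt{Nh_*^3}\,\big(I(x)+\varsigma/2\big)\qquad\text{on }J .
\]
Finally $\bar U$ is negligible on this scale.
\end{proof}

\subsection{The cap}
Near $\sigma$ we cannot afford the error $CL$ of Lemma \ref{guerra}. We avoid it by using a single Poisson process. We parametrize the cap by $t$, and note that $\rho=t/2+O(t^2)$ there.

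\begin{lem}\label{cap}
Let $t_0=QN^{-1/3}$ with $1\le Q\le L$. Let $J=[t_0,(1+\delta)t_0]$ with $0<\delta\le1$, or let $J=(0,t_0]$ and $\delta=1$. Then
\[
\E\sup_{t\in J}\frac{G^\circ}t\le CN^{1/3}\big(\sqrt Q+\delta Q^2\big).
\]
\end{lem}

\begin{proof}
By Jensen's inequality we may replace $G^\circ$ by $G-X$. Put $\tilde\rho=t/2$ for the first kind of interval and $\tilde\rho=t$ for the second. Define $Y$ and $g_0$ as above, with $\tilde\rho$ in place of $\rho$. Mark a single Poisson process with \emph{processes} $Y_j$ and $g_j$ of covariances
\[
N\big[\theta(\sqrt{tt'})-\theta(\sqrt{\tilde\rho\tilde\rho'})\big]\qquad\text{and}\qquad N\Gamma\big[\xi'(\sqrt{tt'})-\xi'(\sqrt{\tilde\rho\tilde\rho'})\big].
\]
These kernels are positive semidefinite because $\tilde\rho/t$ is constant. Repeat the comparison in Lemma \ref{guerra}, with the fields multiplied by $\kappa=t_0/t$ and the Poisson points left unscaled. Both sides now contain exactly one Gumbel variable. With $\E_1$ the expectation over $g_1$, we get
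\begin{equation}\label{capcomp}
\E\sup_J\kappa(G-X+Y)\le\E\log\E_1\exp\sup_J\Phi,
\end{equation}
where $\lambda=1/(1-t)$ and
\[
\Phi=\kappa\Big[\frac{|g+g_0+g_1|^2}{2N\lambda}+\frac{N\lambda t}2-Nf(h)-N\tau(t)\Big]-\frac{\kappa^2N}2\big(\theta(t)-\theta(\tilde\rho)\big).
\]
Let $\Lambda=\log\E_1e^\Phi$ and $v=\xi'(t)-\xi'(\tilde\rho)$. We bound $\E\Lambda$, then $\Lambda-\E\Lambda$, then $\Phi-\Lambda$.

First, $\E\Lambda\le N\kappa\mathcal Q/2$, where
\[
\mathcal Q=\lambda t+\frac{h^2+\xi'(\tilde\rho)}{\lambda-\kappa v}-\frac1\kappa\log\Big(1-\frac{\kappa v}\lambda\Big)-\kappa\big(\theta(t)-\theta(\tilde\rho)\big)-2f(h)-2\tau(t).
\]
This is analytic in $(t,\tilde\rho,h,\kappa)$. Expanding in $(t,\tilde\rho,h)$, one finds that all terms of degree at most two cancel, for every $\kappa$. Also $\mathcal Q=0$ when $\kappa=1$ and $\tilde\rho=\rho$, by \eqref{value}. For the first kind of interval it follows that $|\mathcal Q|\le C(\delta t^3+t^4)$. For the second, $v=0$ and $\mathcal Q=O(t^3)$ does not depend on $\kappa$. In both cases $\E\Lambda\le C(\delta Q^3+1)$.

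Next, the random part of $\Lambda$ is $t_0c(t)|\tilde\gamma|^2$. Here $c$ is bounded with bounded derivative, and $\tilde\gamma$ is $g+g_0$ normalized to variance one. Both $\tilde\gamma$ and $Y/(t\sqrt N)$ are smooth in $\sqrt t$. So the $t$-derivatives of $\Lambda-\E\Lambda$ and of $\kappa Y$ have standard deviation at most $Ct_0\sqrt{N/t}$. The expected suprema of $\Lambda-\E\Lambda$ and $-\kappa Y$ over $J$ are thus at most $C\sqrt{Nt_0^3}=CQ^{3/2}$.

Finally, $\Phi=\Lambda$ for the second kind of interval. For the first kind,
\[
\E_1\exp\sup_J(\Phi-\Lambda)\le1+\int_J\E_1\big[|\dot\Phi-\dot\Lambda|\,e^{\Phi-\Lambda}\big]dt .
\]
The integrand is at most the standard deviation of $\dot\Phi$ under the law of $g_1$ tilted by $e^{\Phi}$. The random part of $\Phi$ is $\frac12|\mathbf u|^2$, with $\mathbf u=\sqrt{\kappa/N\lambda}\,(g+g_0+g_1)$. The coordinates of $\mathbf u$ have variance $O(t_0)$, and those of $\dot{\mathbf u}$ have variance $O(1)$. Under the tilted law the coordinates remain independent and Gaussian, and their second moments, averaged over $g+g_0$, obey the same bounds. So the tilted variance of $\mathbf u\cdot\dot{\mathbf u}$ has mean $O(Nt_0)$, and the integral has mean $O(Q^{3/2})$.

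Insert these three bounds in \eqref{capcomp} and divide by $t_0$.
\end{proof}

\subsection{The equator}
On the equator we need the precision $o(L)$, and this must include the gain $N^{-1/6}$ which the competitors owe to their own ancestors. We import it from Theorem \ref{upper}. To this end we embed the equator in a spiked copy of $H$, whose likelihood ratio we bound first.

Let $\vartheta=1-L^{-1.2}$, $H_*=H_2+\vartheta H_3$ and $\xi_*(q)=q^2/2+\vartheta^2q^3/3$. For a unit vector $\omega$ put
\[
H^\omega(y)=H(y)+N\Big[\frac{(y\cdot\omega)^2}2+\frac{\vartheta(y\cdot\omega)^3}3\Big].
\]
If $\omega$ is uniform, then by the Cameron-Martin formula the law of $H^\omega$ has density
\[
Z(H)=\int e^{H_*(y)-N\xi_*(1)/2}\,dy
\]
with respect to that of $H$. Here $dy$ is the uniform probability measure on the unit sphere.

\begin{lem}\label{LRlem}
For every small $\ve>0$, $\PP[Z(H^\omega)\le N^{1/12+3\ve}]\ge N^{-o(1)}$.
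\end{lem}

\begin{proof}
Fix $\omega$ and write $y=(q,y_\perp)$ with $q=y\cdot\omega$. Then $Z(H^\omega)=Z_{[-1,1]}$, where
\[
Z_J=\int_{q\in J}e^{H_*(y)-N\xi_*(1)/2+N\xi_*(q)}\,dy .
\]
We need two preliminary estimates. Let $\mathsf A$ be a symmetric matrix of size $N-1$ and let $\lambda>\lambda_1(\mathsf A)$. The marginal in $q$ of the measure $e^{\frac N2y_\perp\cdot\mathsf Ay_\perp+\mathsf g\cdot y_\perp}dy$ has density at most
\begin{equation}\label{sphint}
\frac{CN(\lambda-\lambda_2(\mathsf A))}{\sqrt{\det(\lambda-\mathsf A)}}\exp\Big(\frac N2\big[\lambda(1-q^2)-1\big]+\frac1{2N}\,\mathsf g\cdot(\lambda-\mathsf A)^{-1}\mathsf g\Big).
\end{equation}
Indeed, write $dy=2|S^{N-1}|^{-1}\delta(|y|^2-1)d^Ny$ and insert $e^{N\lambda(1-q^2-|y_\perp|^2)/2}=1$. This gives a Gaussian integral, times the density of $|y_\perp|^2$ under a Gaussian law of covariance $(\lambda-\mathsf A)^{-1}/N$. The top two eigendirections alone bound that density by $\frac N2(\lambda-\lambda_2)$. Stirling's formula gives the remaining factor $Ce^{-N/2}$.

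Second, define
\[
\cR(q,\rho)=\xi_*(q)+\frac12\Big[\frac{\rho-q^2}{1-\rho}+\log(1-\rho)-\xi_*(\rho)\Big].
\]
Then $\cR(q,0)\le0$ for $q\le0$. Moreover $2\cR(q,q)=\xi_*(q)-\xi(q)$, and $2\partial_\rho\cR\ge(\rho^2-q^2)/(1-\rho)^2$. Hence
\begin{equation}\label{R}
\cR(q,\rho)\le-\frac{1-\vartheta^2}6q^3+Cq(q-\rho)^2\qquad\text{for }0\le\rho\le q\le0.96 .
\end{equation}

\emph{Large overlaps.} Let $q_1=N^{-1/3}L^{0.9}$. The contribution of $q\le-q_1$ and of $q\ge0.95$ has expectation $o(1)$. Cover $[q_1,0.95]$ by $O(L^2)$ intervals $J=[\rho,(1+1/L)\rho]$. Put $v=\xi_*'(\rho)$ and $\theta_*=\rho v-\xi_*(\rho)$. Then $\xi_*(R)+\theta_*\ge vR$ on $[-1,1]$. By \eqref{kahane} with $\phi(x)=x^\alpha$ and $0<\alpha<\frac12$,
\[
e^{-\alpha(1-\alpha)N\theta_*/2}\,\E Z_J^\alpha\le\E\Big(\int_{q\in J}e^{\mathsf g\cdot y-Nv/2+N\xi_*(q)}dy\Big)^\alpha,
\]
with $\mathsf g$ of variance $Nv$. Apply \eqref{sphint} with $\mathsf A=0$ and $\lambda=1/(1-\rho)$, and integrate over $\mathsf g$. Since $v^2/(2\lambda^2)-\theta_*=O(\rho^3)$, we find
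\[
\E Z_J^\alpha\le2\exp\Big(\alpha\big[CL+N\sup_{q\in J}\cR(q,\rho)\big]+C\alpha^2N\rho^3\Big).
\]
Take $\alpha=cL^{-1.2}$. By \eqref{R} and $N\rho^3\ge L^{2.7}$, we get $\PP[Z_J\ge1]\le2e^{-cL^{0.3}}$. So the total contribution of $|q|\ge q_1$ is at most $CL^2$, with probability tending to one.

\emph{Small overlaps.} Cover $[-q_1,q_1]$ by $O(L^{0.9})$ intervals $J=N^{-1/3}[j,j+1]$, and put $\rho=N^{-1/3}\max(j,0)$. We claim that
\begin{equation}\label{small}
\E\log Z_J\le\big(\tfrac1{12}+2\ve\big)L .
\end{equation}
This time we keep most of the quadratic part. Let $\eta=N^{-1/3+\ve}$ and $\beta^2=1-2\eta$. In law, $H_*=\beta H_2+\sqrt\eta H_2'+\sqrt\eta H_2''+\vartheta H_3$, with independent copies $H_2',H_2''$ of $H_2$. Let $\xi_\circ(R)=\eta R^2+\vartheta^2R^3/3$, $v=\xi_\circ'(\rho)$ and $\theta_\circ=\rho v-\xi_\circ(\rho)$. Add to $H_*$ an independent Gaussian constant of variance $N\theta_\circ$, and apply \eqref{kahane} with $\phi(x)=\log(x+e^{-N^{2\ve}})$ in two stages.

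In the first stage we replace $\sqrt\eta H_2'$, with its share of the constant, by the linear field tangent at $\rho$. This can only increase $\E\phi$. In the second stage we do the same with $\sqrt\eta H_2''+\vartheta H_3$. The difference of the covariances is
\[
N(R-\rho)^2\Big[\frac\eta2+\frac{\vartheta^2}3(R+2\rho)\Big],
\]
which is nonnegative unless $R<-\eta$. For such $R$, the total covariance along the interpolation is at most $N[\frac{1-\eta}2R^2+\theta_\circ]$. Two points with $q,q'\in J$ and $R<0$ satisfy $\hat R\le R$, where $\hat R$ is the cosine of the angle between $y_\perp$ and $y'_\perp$. The density of $\hat R$ is at most $C\sqrt Ne^{-N\hat R^2/2}$. Since $|\phi''|\le e^{2N^{2\ve}}$, the region $R<-\eta$ contributes to \eqref{kahane} at most
\[
N^C\exp\big(2N^{2\ve}+N\theta_\circ+CNq_1^3-N\eta^3/2\big)=o(1).
\]
We conclude that $\E\log Z_J\le N\theta_\circ/2+\E\phi(\tilde Z)+o(1)$, where
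\[
\tilde Z=\int_{q\in J}\exp\Big(\beta H_2(y)-\frac{N\beta^2}4+\mathsf g\cdot y-\frac{Nv}2+N\xi_*(q)\Big)dy
\]
and $\mathsf g$ has variance $Nv$.

Let $A^\perp$ be the minor of $A$ on $\omega^\perp$. The coefficient of $y_\perp$ in the exponent is a Gaussian vector $\mathsf g_q$, affine in $q$ and independent of $A^\perp$, of variance $N(v+\beta^2q^2)\le CN\eta q_1$. The random terms which do not involve $y_\perp$ are $o(1)$. Apply \eqref{sphint} with
\[
\mathsf A=\beta A^\perp,\qquad\lambda=\frac1{1-\rho}+\beta^2(1-\rho).
\]
In \eqref{sc}, $\ell=\lambda/\beta$ corresponds to $\mathfrak m=\beta(1-\rho)$, and $\ell-2$ is of order $\eta^2$. By rigidity, w.o.p.\ $\lambda_1(\mathsf A)<\lambda\le\lambda_2(\mathsf A)+C\eta^2$, and
\[
\tr(\lambda-\mathsf A)^{-1}=N(1-\rho)+O(N^{o(1)}\eta^{-2}),\qquad\tr(\lambda-\mathsf A)^{-2}\le CN/\eta .
\]
Given $A^\perp$, the quadratic form in \eqref{sphint} therefore has mean $\frac N2(1-\rho)(v+\beta^2q^2)+o(1)$. Its centered part is $O(N^{\ve/2}L)$ in every $L^p$. The $q$-derivative of the centered part has standard deviation $O(\sqrt{Nq_1})$, so the supremum of the centered part over $J$ has mean $O(L^{0.45})$. By \eqref{logdet},
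\[
-\frac12\E\log|\det(\lambda-\mathsf A)|=\frac N2\log(1-\rho)-\frac N4\beta^2(1-\rho)^2-\frac14\log\eta+O(1).
\]
Together with $N\theta_\circ/2$, the terms proportional to $N$ add up to exactly $N\cR(q,\rho)$. This is at most $CL^{0.9}$ on $J$. The bound on $\tilde Z$ exceeds $e^{-N^{2\ve}}$ w.o.p., so replacing $\phi$ by the logarithm costs $O(1)$. Altogether
\[
\E\log Z_J\le\log(N\eta^2|J|)-\tfrac14\log\eta+o(L)=\big(\tfrac1{12}+\tfrac74\ve+o(1)\big)L,
\]
which proves \eqref{small}.

\emph{Conclusion.} Let $\bar H_*$ be the average of $H_*$ over the rotations fixing $\omega$. Its supremum over $|q|\le2q_1$ is tight. By Jensen's inequality, \eqref{small} remains true with $H_*-\bar H_*$ in place of $H_*$. The function $\log Z_J$ is convex and invariant, so \eqref{median} applies to it. Hence there is a set of values of $\bar H_*$, of probability at least $\frac12$, on which each of the following events has conditional probability at least $\frac12$: the $O(L^{0.9})$ events $\{Z_J\le CN^{1/12+2\ve}\}$, and the event that $|q|\geq q_1$ contributes at most $CL^2$. Lemma \ref{corr} finishes the proof.
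\end{proof}

\begin{lem}\label{equator}
For every $x>-\frac7{12}$, $\PP[G^\circ\le xL\text{ on the equator}]\ge N^{-o(1)}$.
\end{lem}

\begin{proof}
Fix an integer $k$ with $(k+1)r\ge3$. In this proof $H$ and $H^\omega$ are the fields with $N$ replaced by $n=N+k$. Let $\mathcal S$ be the shell $r\le|y|^2\le r+N^{-1/2}$ in $\R^n$. Radial second derivatives are $O(N)$ w.o.p. So the maximum of $H-n\tau(|y|^2)$ over $\mathcal S$ exceeds its maximum over the two boundary spheres by $O(1)$.

Let $u=(-\frac7{12}+4\ve)L$, and let $\omega$ be uniform. By Theorem \ref{upper},
\[
\PP\Big[Z(H^\omega)\le n^{1/12+3\ve},\ \max_{\mathcal S}(H^\omega-n\tau)>u\Big]\le N^{1/12+3\ve-2/3+o(1)}e^{-u}=N^{-\ve+o(1)}.
\]
With Lemma \ref{LRlem} this gives
\begin{equation}\label{shell}
\PP\Big[\max_{\mathcal S}(H^\omega-n\tau)\le u\Big]\ge N^{-o(1)} .
\end{equation}
By symmetry the same holds for fixed $\omega$. It remains to find a copy of the equator inside $\mathcal S$.

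Let $e_0=\omega,e_1,\dots,e_k$ be obtained from $\omega,A\omega,\dots,A^k\omega$ by the Gram-Schmidt procedure, and let $\cV$ be their span. The compression of $A$ to $\cV$ is tridiagonal. W.o.p.\ its diagonal entries are $O(L/\sqrt N)$ and its off-diagonal entries are $1+O(L/\sqrt N)$. We condition on the $e_j$ and on this compression. Then $Ae_j\in\cV$ for $j<k$. The projection of $Ae_k$ on $\cV^\perp\cong\R^{N-1}$ and the compression of $A$ to $\cV^\perp$ keep their independent Gaussian laws.

To a point $(a,z)$ of the equator we associate
\[
y=p+\sqrt{1-|p|^2}\,z,\qquad p=\mathsf x\,(e_0+\dots+e_k),\qquad z\in\cV^\perp,
\]
where $\mathsf x=\mathsf x(a)=h+O(h^3)$ is specified below. Since $|a|\le|p|\le Ch_0$, we have $y\in\mathcal S$. W.o.p., uniformly in $a$,
\[
H^\omega(p)-n\tau(|p|^2)=n\Big[k\mathsf x^2+\frac{\mathsf x^2}2+\frac{\vartheta\mathsf x^3}3-(k+1)\mathsf x^2\Big]+o(1)=-Nf(h)+O(L^{0.9}).
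\]
The field $H^\omega(y)-H^\omega(p)$ is conditionally a centered Gaussian field. Its covariance is $n[\Xi\,z\cdot z'+\xi(\tilde\Gamma z\cdot z')]$, where $\tilde\Gamma=\Gamma(\sqrt{k+1}\,\mathsf x,\sqrt{k+1}\,\mathsf x')$ and
\[
\Xi=\sqrt{(1-|p|^2)(1-|p'|^2)}\,\Big[\mathsf x\mathsf x'+\frac{(p\cdot p')^2}{1-p\cdot p'}\Big].
\]
Replacing $n$ by $N$ in this covariance and in $n\tau(|z|^2)$ changes the maximum by $O(1)$ w.o.p. We choose the smooth function $\mathsf x(a)$ so that $\Xi=h^2$ on the diagonal. Then $\Xi=hh'(1+O((a-a')^2))$. By the choice of $k$ we also have $\Gamma-\tilde\Gamma\ge\frac12(a-a')^2$.

Now compare with the field $g\cdot z+U$ of Lemma \ref{pinned}. The variances agree. With $R=z\cdot z'$, the covariance of $g\cdot z+U$ minus the new one is at least
\[
N(a-a')^2\big(R^2/6-Ch_0^2|R|\big)\ge-CNh_0^4(a-a')^2 .
\]
Let $a_0$ be the largest value of $|a|$ on the equator, and let $\varpi^2=CNh_0^6$. We add $\varpi\cN_0$ to $g\cdot z+U$, and $\varpi(\cN_1\cos\frac a{a_0}+\cN_2\sin\frac a{a_0})$ to the new field. These terms are $o(1)$ w.o.p., and they make the difference of the covariances nonnegative. Slepian's inequality and \eqref{shell} now give
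\[
\PP\big[G-X\le u+CL^{0.9}\text{ on the equator}\big]\ge N^{-o(1)} .
\]
Since $\sup|\bar U|\le\ve L$ w.o.p.\ and $\ve$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{lower}]
We use Lemma \ref{KR} for $u\in[xL,xL+1]$, and we restrict to the event
\[
N^{1/3}L^{0.6}\le V\le N^{1/3}L .
\]
By \eqref{LR} it has probability at least $e^{-CL^{0.9}}=N^{-o(1)}$. On this event $D=o(1)$.

By \eqref{topeig}, given $V$, the spectrum of $B$ is that of $B_0$ tilted by a decreasing function. The density of the ordered GOE eigenvalues is log-supermodular. By the FKG inequality we can therefore couple the matrices so that $B\le B_0$. In view of \eqref{palm}, it remains to show, uniformly in these $u$ and $V$, that
\begin{equation}\label{final}
\PP\big[G+u\phi_0+V\phi_1\le u\text{ on }[-\sqrt r,\sqrt r]\big]\ge N^{-1/6-o(1)} .
\end{equation}

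Fix $\ve>0$ and $x'\in(-\frac7{12},x)$. By Lemma \ref{sinai}, choose $M$ and $\varsigma$ so that the right side in Lemma \ref{blocks} exceeds $M^{-1/4-\ve}$. By that lemma there is $h_1>0$ such that, for large $N$, the probability on its left side exceeds $M^{-1/4-\ve}$ whenever $h_0\le h_*\le h_1$. We impose the following conditions on $G^\circ$.
\begin{enumerate}
\item Where $h\le-h_0$, we ask that $G^\circ\le-L$. There \eqref{ann} gives $\E e^{G-X}\le e^{N(h^2/2-f(h))}\le e^{-N|h|^3/3}$. A union bound over a grid shows that the probability tends to one.
\item On the equator we ask that $G^\circ\le x'L$. The probability is $N^{-o(1)}$, by Lemma \ref{equator}.
\item At each end of $(0,\sqrt r)$ we cover $h_0\le h\le h_1$ by at most $L/(3\log M)$ intervals as in Lemma \ref{blocks}. On each of them we ask that $G^\circ\le-\varsigma\sqrt{Nh^3}$, which implies $G^\circ\le-L$. The product of the probabilities is at least $N^{-\frac23(\frac14+\ve)}$.
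\item Where $h\ge h_1$, we ask that $G^\circ\le C_1\sqrt Nh^2$. For a large constant $C_1$ the probability is at least $\frac12$, by Lemma \ref{guerra} and \eqref{median}.
\item On the cap we ask that $G^\circ\le CN^{1/3}L^{0.55}\,t$. We cover the cap by $(0,N^{-1/3}]$ and $O(L^{0.85}\log L)$ intervals as in Lemma \ref{cap}, with $\delta=L^{-0.85}$ and $Q\le CL^{0.7}$. On each of them the probability is at least $\frac12$, by \eqref{median}.
\end{enumerate}
By Lemma \ref{corr}, all these conditions hold together with probability at least $N^{-1/6-\ve}$.

Independently of them, we ask that $|\bar U|\le Ct$ and that $X\le-(C_1+2)\sqrt Nh^2$. The first condition has probability at least $\frac12$. The second has a positive probability which does not depend on $N$. Indeed, $X/(\sqrt Nh^2)$ is a bounded process whose law does not depend on $N$, and the polynomial $a^2(\sqrt r-a)^2$, which is comparable to $h^2$, lies in the Cameron-Martin space of $X/\sqrt N$.

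Suppose that all conditions hold. By \eqref{phi},
\[
G+u\phi_0+V\phi_1\le G^\circ-(C_1+1)\sqrt Nh^2+\begin{cases}C,&a\le\sqrt r/2,\\ u-cN^{1/3}L^{0.6}\,t,&a\ge\sqrt r/2.\end{cases}
\]
In each of the five regions the right side is at most $u$ for large $N$. Since $\ve$ is arbitrary, this proves \eqref{final} and the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ai} E. A\"id\'ekon, Convergence in law of the minimum of a branching random walk, Ann. Probab. 41 (2013).
\bibitem{ABBS} E. A\"id\'ekon, J. Berestycki, \'E. Brunet, Z. Shi, Branching Brownian motion seen from its tip, Probab. Theory Related Fields 157 (2013).
\bibitem{ASS} M. Aizenman, R. Sims, S. Starr, Extended variational principle for the Sherrington-Kirkpatrick spin-glass model, Phys. Rev. B 68 (2003).
\bibitem{ABK} L.-P. Arguin, A. Bovier, N. Kistler, Genealogy of extremal particles of branching Brownian motion, Comm. Pure Appl. Math. 64 (2011).
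\bibitem{ABK2} L.-P. Arguin, A. Bovier, N. Kistler, The extremal process of branching Brownian motion, Probab. Theory Related Fields 157 (2013).
\bibitem{AL} P. M. Aronow, P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model, arXiv:2609.09103.
\bibitem{ABC} A. Auffinger, G. Ben Arous, J. \v Cern\'y, Random matrices and complexity of spin glasses, Comm. Pure Appl. Math. 66 (2013).
\bibitem{AW} J.-M. Aza\"is, M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.
\bibitem{BL} M. Biskup, O. Louidor, Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field, Adv. Math. 330 (2018).
\bibitem{Bo} E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington-Kirkpatrick model, Comm. Math. Phys. 325 (2014).
\bibitem{BH1} A. Bovier, L. Hartung, Variable speed branching Brownian motion 1. Extremal processes in the weak correlation regime, ALEA 12 (2015).
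\bibitem{BH2} A. Bovier, L. Hartung, From 1 to 6: a finer analysis of perturbed branching Brownian motion, arXiv:1808.05445.
\bibitem{BK} A. Bovier, I. Kurkova, Derrida's generalized random energy models 2: models with continuous hierarchies, Ann. Inst. H. Poincar\'e Probab. Statist. 40 (2004).
\bibitem{Br} M. Bramson, Maximal displacement of branching Brownian motion, Comm. Pure Appl. Math. 31 (1978).
\bibitem{CS} W.-K. Chen, A. Sen, Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models, Comm. Math. Phys. 350 (2017).
\bibitem{DRZ} J. Ding, R. Roy, O. Zeitouni, Convergence of the centered maximum of log-correlated Gaussian fields, Ann. Probab. 45 (2017).
\bibitem{DH} H. Du, B. Huang, Fluctuations of the Sherrington-Kirkpatrick free energy at critical temperature, arXiv:2607.02172.
\bibitem{Eh} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, Math. Scand. 53 (1983).
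\bibitem{EYY} L. Erd\H os, H.-T. Yau, J. Yin, Rigidity of eigenvalues of generalized Wigner matrices, Adv. Math. 229 (2012).
\bibitem{FB} Y. V. Fyodorov, J.-P. Bouchaud, Statistical mechanics of a single particle in a multiscale random potential: Parisi landscapes in finite dimensional Euclidean spaces, arXiv:0711.4006.
\bibitem{FL} Y. V. Fyodorov, P. Le Doussal, Hessian spectrum at the global minimum of high-dimensional random landscapes, arXiv:1806.05294.
\bibitem{FS} Y. V. Fyodorov, H.-J. Sommers, Classical particle in a box with random potential: exploiting rotational symmetry of replicated Hamiltonian, Nuclear Phys. B 764 (2007).
\bibitem{Gu} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, Comm. Math. Phys. 233 (2003).
\bibitem{HS} B. Huang, M. Sellke, A constructive proof of the spherical Parisi formula, arXiv:2311.15495.
\bibitem{JT} A. Jagannath, I. Tobasco, Low temperature asymptotics in spherical mean field spin glasses, arXiv:1602.00657.
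\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).
\bibitem{JKOP} I. Johnstone, Y. Klochkov, A. Onatski, D. Pavlyshyn, Spin glass to paramagnetic transition and triple point in spherical SK model, J. Stat. Phys. 191 (2024).
\bibitem{Ka} J.-P. Kahane, Sur le chaos multiplicatif, Ann. Sci. Math. Qu\'ebec 9 (1985).
\bibitem{KS} N. Kistler, M. A. Schmidt, From Derrida's random energy model to branching random walks: from 1 to 3, Electron. Commun. Probab. 20 (2015).
\bibitem{LS} S. Lalley, T. Sellke, A conditional limit theorem for the frontier of a branching Brownian motion, Ann. Probab. 15 (1987).
\bibitem{La} B. Landon, Free energy fluctuations of the 2-spin spherical SK model at critical temperature, arXiv:2010.06691.
\bibitem{LR} M. Ledoux, B. Rider, Small deviations for beta ensembles, Electron. J. Probab. 15 (2010).
\bibitem{MZ} P. Maillard, O. Zeitouni, Slowdown in branching Brownian motion with inhomogeneous variance, Ann. Inst. H. Poincar\'e Probab. Statist. 52 (2016).
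\bibitem{NT} S. Nakamura, H. Tsuji, The Gaussian correlation inequality for centered convex sets and the case of equality, arXiv:2504.04337.
\bibitem{PZ} E. Paquette, O. Zeitouni, The extremal landscape for the C$\beta$E ensemble, Forum Math. Sigma 13 (2025).
\bibitem{Si} Ya. G. Sinai, Distribution of some functionals of the integral of a random walk, Theoret. and Math. Phys. 90 (1992).
\bibitem{Su} E. Subag, Following the ground states of full-RSB spherical spin glasses, Comm. Pure Appl. Math. 74 (2021).
\bibitem{SZ} E. Subag, O. Zeitouni, The extremal process of critical points of the pure $p$-spin spherical spin glass model, Probab. Theory Related Fields 168 (2017).
\end{thebibliography}
\end{document}
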